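# Uniqueness of finite-energy solutions of the energy-critical NLS in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$. We prove that a distributional solution of the defocusing energy-critical Schrödinger equation on $\mathbb R^d$, or on a rectangular torus $\mathbb T^d$, is the global strong solution as soon as its energy is finite at all but countably many times. No bound on the energy is assumed. Chen, Holmer and Shen proved this for $d=3,4$ and for solutions in $L^\infty_{\rm loc}H^1$. On $\mathbb T^d$ with $d\ge5$ the nonlinearity is not a polynomial, and even uniqueness in $C_tH^1$ is new. For the focusing equation we show that uniqueness of bounded weak solutions is equivalent to the absence of type II blow-up.

## 1. Introduction

Let $d\ge3$, $a=\frac4{d-2}$ and $2^*=\frac{2d}{d-2}=a+2$. Let $\Lambda$ be $\mathbb R^d$ or a rectangular torus $\mathbb T^d$, rational or not. We study
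$$i\partial_tu+\Delta u=F(u),\qquad F(z)=\mu|z|^az,\tag{NLS}$$
where $\mu=1$ (defocusing) or $\mu=-1$ (focusing). The energy space $\mathcal H$ is $H^1(\mathbb T^d)$ or $\dot H^1(\mathbb R^d)=\{f\in L^{2^*}:\nabla f\in L^2\}$.

A *distributional solution* on an open interval $I$ is a function $u\in L^{1+a}_{\rm loc}(I\times\Lambda)$ that satisfies (NLS) in distributions. Integrating the equation in time shows that $u$ has a unique representative in $C(I;\mathcal D'(\Lambda))$. We always use this representative. We distinguish three classes of solutions.

* A *finite-energy solution* is a distributional solution with $u(t)\in\mathcal H$ for all but countably many $t$.
* A *bounded weak solution* on an interval $J$ is a bounded, weakly continuous map $J\to\mathcal H$ that solves (NLS) in the interior of $J$.
* A *strong solution* on $J$ is a map in $C(J;\mathcal H)$ that solves (NLS) in the interior of $J$.

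Closed balls of $\mathcal H$ are weakly compact, hence closed in $\mathcal D'$. So every solution in $L^\infty_{\rm loc}(I;H^1)$ is a finite-energy solution.

### Previous results

The best previous result on weak solutions is due to Chen, Holmer and Shen [CHS, Theorem 1.1]. It states that for $\mu=1$ and $\Lambda\in\{\mathbb R^3,\mathbb T^3,\mathbb R^4,\mathbb T^4\}$, every solution in $L^\infty_{\rm loc}(I;H^1)$ is the global strong solution. Their proof uses multilinear estimates on tori, the defocusing sign, and a time at which the energy is close to its supremum.

Uniqueness of strong solutions is called unconditional uniqueness. It is classical on $\mathbb R^d$ [Ca, CKSTT, TV]. On tori, the energy-critical case was proved by Chen and Holmer for $\mathbb T^3$ and $\mathbb T^4$ [CH1, CH2], and by Shen for quadratic polynomials in $u,\bar u$ on $\mathbb T^6$ [Sh]. Luo and Zheng treated the cubic equation in $H^{1/2}(\mathbb T^3)$ [LZ]. All these periodic results concern polynomial nonlinearities.

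For (NLS) on $\mathbb T^d$ with $d\ge5$, Kwak and Kwon proved local well-posedness [KK], and Kwak proved global well-posedness for $\mu=1$ [Kw]. Their uniqueness statements require an auxiliary space $Y^1$. To my knowledge, unconditional uniqueness was open in these dimensions.

### New results

**Theorem A.** *Let $d\ge3$, let $\Lambda=\mathbb R^d$ or $\mathbb T^d$, and let $\mu=1$. Let $u$ be a finite-energy solution on an open interval $I$. Then $u\in C(I;\mathcal H)$ and*
$$u(t)=\Phi(t-t_0)u(t_0)\qquad\text{for all }t,t_0\in I,$$
*where $\Phi$ is the global strong flow.*

This removes both the restriction on the dimension and the a priori bound from [CHS]. The main step is the periodic case of the next theorem.

**Theorem B.** *Let $d\ge3$ and $\mu=\pm1$. Two strong solutions on an interval that agree at one time are equal. On $\mathbb T^d$ this holds for every $F:\mathbb C\to\mathbb C$ satisfying*
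$$F(0)=0,\qquad |F(z)-F(w)|\le C_F(1+|z|^a+|w|^a)|z-w|.\tag{1.1}$$

Condition (1.1) covers $\pm|z|^\alpha z$ for all $0<\alpha\le\frac4{d-2}$.

Let $u$ be a distributional solution on $I$. A time is *regular* if $u$ is strong in a neighbourhood of it. The other times form the *singular set* $\Sigma$, which is closed in $I$. We call $T\in I$ a *blow-up time* if $u$ is strong on some open interval with endpoint $T$, and has no limit in $\mathcal H$ as $t\to T$ within that interval.

**Theorem C.** *Let $d\ge3$ and $\mu=\pm1$, and let $u$ be a finite-energy solution on $I$.*

1. *The blow-up times are dense in $\Sigma$. In particular, $\Sigma$ is nowhere dense.*
2. *If $u(t)$ is the datum of a global strong solution for a dense set of $t\in I$, then $u$ is the restriction of a global strong solution.*

Let $W=(1+\frac{|x|^2}{d(d-2)})^{-(d-2)/2}$ be the ground state. For the focusing equation on $\mathbb R^d$, part 2 applies if, at a dense set of times, both the energy and the kinetic energy of $u(t)$ are below those of $W$. The required global existence is in [KV1] for $d\ge5$, in [Do] for $d=4$, and in [SZ, ChH] for $d=3$.

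**Corollary D.** *Let $\mu=-1$ and $0<\kappa\le\infty$. The following are equivalent.*

* *(U$_\kappa$) Two bounded weak solutions on an open interval, both with $\sup_t\|\cdot\|_{\mathcal H}<\kappa$, are equal if they agree at one time.*
* *(N$_\kappa$) Every strong solution on a bounded interval $(T_0,T)$ with $\sup_t\|\cdot\|_{\mathcal H}<\kappa$ has a limit in $\mathcal H$ as $t\uparrow T$.*

*Property (U$_\kappa$) holds with $\kappa=\|\nabla W\|_2$ on $\mathbb R^d$ for $d\ge5$, and for radial solutions when $d=3,4$. On $\mathbb R^3$ it fails for every $\kappa>\|\nabla W\|_2$, even for radial solutions.*

Thus Theorem A is false for the focusing sign, and the radial uniqueness threshold on $\mathbb R^3$ is sharp.

### Method and credit

Section 3 proves a Strichartz estimate on $\mathbb T^d$ with no loss of derivatives, in a norm that depends only on the modulus of the function. Because of it, pointwise bounds on $F$ suffice. It replaces the bilinear estimate of [KK], and it needs no time regularity of the potential. The proof uses the slab decomposition of Herr, Tataru and Tzvetkov [HTT] and a decomposition by decreasing rearrangement, as in Keel and Tao [KT].

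Section 4 shows that a weak solution with small free evolutions obeys the critical Strichartz bounds. We measure frequency $N$ on time intervals of length $\lambda N^{-2}$ and induct on $\lambda$. Frequency-dependent time intervals are a familiar device; see [BGT]. The strategy of first extracting space-time bounds from the equation also appears in [LZ], with a different mechanism.

Section 6 replaces the energy argument of [CHS] by a Baire category argument, modelled on the Cantor–Young uniqueness theory for trigonometric series.

## 2. Notation and quoted results

Implicit constants depend only on $d$, $\Lambda$, $C_F$ and the fixed exponents. We normalize the measure of $\mathbb T^d$ to be $1$ and write $f=\sum_{\xi\in\Gamma}\hat f(\xi)e^{ix\cdot\xi}$, where $\Gamma$ is the dual lattice. For $Q\subset\mathbb R^d$, $f_Q$ denotes the part of this sum with $\xi\in Q$.

The numbers $M,N,R\ge1$ are dyadic. The operator $P_{\le N}$ has symbol $\varphi(\xi/N)$, where $\varphi$ is real, smooth, radial, equal to $1$ for $|\xi|\le1$ and equal to $0$ for $|\xi|\ge2$. Put $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$, and $\|f\|_{B^s_{p,l}}=\|N^s\|P_Nf\|_p\|_{\ell^l_N}$.

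We use the standard embedding $B^0_{p,2}\subset L^p$ for $2\le p<\infty$, and the equivalence
$$\|f\|_{B^s_{p,\infty}}\sim\|f\|_p+\sup_{y\ne0}|y|^{-s}\|f(\cdot+y)-f\|_p,\qquad 0<s<1.\tag{2.1}$$
Finally, set
$$q_0=\frac{2(d+2)}d<\min(4,2^*),\qquad \sigma(p)=\frac d2-\frac{d+2}p .$$

Theorems A–C rely on the following results.

**(S) Periodic Strichartz estimate** ([BD], [KV3, Theorem 1.1]). For $p>q_0$,
$$\|e^{it\Delta}P_{\le N}f\|_{L^p([0,1]\times\mathbb T^d)}\lesssim N^{\sigma(p)}\|f\|_2 .$$

**(KT) Endpoint Strichartz estimate** [KT]. On $\mathbb R^d$, the operator $G\mapsto\int_{t_0}^te^{i(t-s)\Delta}G(s)\,ds$ is bounded from $L^1_tL^2_x+L^2_tL_x^{(2^*)'}$ to $L^\infty_tL^2_x\cap L^2_tL_x^{2^*}$.

**(CK) Christ–Kiselev lemma** [CK]. Let $k(t,s):Y\to Z$ be a continuous operator-valued kernel between Banach spaces, and let $1\le p_1<p_2<\infty$. Suppose $G\mapsto\int_Ik(t,s)G(s)\,ds$ is bounded from $L^{p_1}(I;Y)$ to $L^{p_2}(I;Z)$. Then so is the operator restricted to $s<t$, and its norm is larger by at most a factor $C(p_1,p_2)$.

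**(LWP) Local existence and continuous dependence.** Let $\mu=\pm1$, $f\in\mathcal H$ and $\varepsilon>0$. There is $\tau>0$ such that every $g$ with $\|g-f\|_{\mathcal H}\le\tau$ is the value at $t=0$ of a strong solution on $[-\tau,\tau]$ that stays within distance $\varepsilon$ of $f$. See [CW, TV, KV2] for $\mathbb R^d$. See [HTT, KV3, KK] and [Kw, Proposition 1.1] for $\mathbb T^d$.

**(GWP) Global existence.** For $\mu=1$, every $f\in\mathcal H$ is the datum of a strong solution $\Phi(t)f$ defined on $\mathbb R$. See [CKSTT, RV, Vi] for $\mathbb R^d$. For tori, see [IP, Yu] when $d=3,4$, and [Kw, Theorem 1.2] for all $d\ge3$.

The proof of Theorem B uses neither (LWP) nor (GWP). Only Theorem A uses (GWP).

## 3. A Strichartz estimate on the torus without loss

Fix $q\in(q_0,\infty)$ and define
$$\frac1r=1-\frac2q,\qquad \gamma=2\sigma(q)=\frac{d+2}r-2>0,\qquad B=B^\gamma_{r,\infty}(\mathbb T^d).$$
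For measurable functions on $\mathbb T^d$, let
$$\|\phi\|_E^2=\sup\Big\{\int V|\phi|^2:\ V\ge0,\ \|V\|_B\le1\Big\},\qquad \|G\|_{E'}=\sup_{\|\phi\|_E\le1}\int|G||\phi| .$$
These are translation-invariant Banach function norms, and they are monotone in the modulus of the function. Convolution with $k$ has norm at most $\|k\|_1$ on $E$.

Since $1\in B\subset L^r$, we have
$$\|\phi\|_2\lesssim\|\phi\|_E\lesssim\|\phi\|_q.\tag{3.1}$$
The Cauchy–Schwarz inequality gives
$$\|V\phi\|_{E'}\le\|V\|_B\|\phi\|_E\qquad(V\ge0).\tag{3.2}$$

**Theorem 3.1.** $\ \|e^{it\Delta}f\|_{L^q([0,1];E)}\lesssim\|f\|_2$.

In this section, space-time norms are taken over $[0,1]\times\mathbb T^d$. The letter $\delta$ denotes positive exponents that may change from line to line.

**Lemma 3.2.** *Let $q_0<p<\infty$. If $\hat f$ is supported on at most $n$ points of a cube of side $R$, then*
$$\|e^{it\Delta}f\|_{L^p_{t,x}}\lesssim R^{\sigma(p)}\min(1,n/R^d)^\delta\|f\|_2 .$$

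*Proof.* For $\xi_0\in\Gamma$ we have the Galilean identity
$$|e^{it\Delta}(e^{ix\cdot\xi_0}g)(x)|=|(e^{it\Delta}g)(x-2t\xi_0)|.$$
Together with (S), it gives the bound $R^{\sigma(p_1)}\|f\|_2$ in $L^{p_1}_{t,x}$ for every $p_1>q_0$. By Cauchy–Schwarz, the $L^\infty_{t,x}$ norm is at most $R^{\sigma(\infty)}(n/R^d)^{1/2}\|f\|_2$. Now apply Hölder's inequality between some $p_1\in(q_0,p)$ and $\infty$, using that $\sigma(p)$ is affine in $1/p$. ∎

The next lemma is a version of the bilinear estimate of [HTT].

**Lemma 3.3.** *Let $Q,Q'$ be cubes of side $R$ with $\operatorname{dist}(Q,Q')\ge LR$, where $1\le L\le R$. Then*
$$\|e^{it\Delta}f_Q\cdot e^{it\Delta}f_{Q'}\|_{L^2_{t,x}}\lesssim R^{2\sigma(4)}L^{-\delta}\|f_Q\|_2\|f_{Q'}\|_2 .$$

*Proof.* By the Galilean identity we may assume $0\in Q'$. Pick $\xi_0\in Q$, and put $D=|\xi_0|\ge LR$ and $\omega=R/L\ge1$. Then $D\omega\ge R^2$. Split $Q$ into the slabs
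$$Q_k=\{\xi\in Q:\ k\omega\le(\xi-\xi_0)\cdot\xi_0/D<(k+1)\omega\},\qquad k\in\mathbb Z .$$
Since $\omega\ge1$, each slab contains $O(\omega R^{d-1})=O(R^d/L)$ points of $\Gamma$. For $\xi\in Q_k$ and $\xi'\in Q'$,
$$|\xi|^2+|\xi'|^2=D^2+2kD\omega+O(D\omega).$$

Choose a Schwartz function $\chi(t)$ with $|\chi|\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\chi\subset[-1,1]$. The functions $\chi(t)\,e^{it\Delta}f_{Q_k}\cdot e^{it\Delta}f_{Q'}$ have boundedly overlapping time-frequency supports. They are therefore almost orthogonal in $L^2(\mathbb R\times\mathbb T^d)$.

Apply Hölder's inequality and Lemma 3.2 with $p=4$ on each unit time interval, and use the decay of $\chi$. The $k$-th function then has norm $\lesssim R^{2\sigma(4)}L^{-\delta}\|f_{Q_k}\|_2\|f_{Q'}\|_2$. Square and sum over $k$. ∎

Let $\mathcal Q_R$ be the partition of $\mathbb R^d$ into the cubes $R(n+[0,1)^d)$, $n\in\mathbb Z^d$. For $q_0<p<\infty$ and a trigonometric polynomial $f$, define
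$$S_{R,p}(f)=R^{-\sigma(p)}\Big\|\Big(\sum_{Q\in\mathcal Q_R}|e^{it\Delta}f_Q|^2\Big)^{1/2}\Big\|_{L^p_{t,x}} .$$
This quantity satisfies the triangle inequality in $f$.

**Lemma 3.4.**

1. *If $\hat f$ is supported on at most $n$ points, then $S_{R,p}(f)\lesssim\min(1,n/R^d)^\delta\|f\|_2$.*
2. *If $\|f\|_2\le A$ and $\|\hat f\|_\infty\le\epsilon R^{-d/2}A$ with $R^{-d}\le\epsilon\le1$, then $S_{R,p}(f)\lesssim\epsilon^\delta A$.*

*Proof.* Part 1 follows from the triangle inequality in $L^{p/2}$ and Lemma 3.2.

For part 2, normalize $A=1$ and put $m_Q=\|f_Q\|_2^2$. Then $\sum_Qm_Q\le1$ and $m_Q\lesssim\epsilon^2$. We first take $p=4$ and expand:
$$S_{R,4}(f)^4=R^{-4\sigma(4)}\sum_{Q,Q'}\|e^{it\Delta}f_Q\cdot e^{it\Delta}f_{Q'}\|_{L^2_{t,x}}^2 .$$
Let $L=\epsilon^{-1/d}\in[1,R]$. Each $Q$ has $O(L^d)$ cubes $Q'$ at distance less than $LR$. By Lemma 3.2, these pairs contribute $\lesssim\sum_Qm_QL^d\epsilon^2\le\epsilon$. By Lemma 3.3, the other pairs contribute $\lesssim L^{-2\delta}$. This proves part 2 for $p=4$.

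If $p\ne4$, choose $p_1\in(q_0,\infty)$ so that $p$ lies strictly between $4$ and $p_1$. Hölder's inequality gives $S_{R,p}\le S_{R,4}^\theta S_{R,p_1}^{1-\theta}$ for some $\theta\in(0,1)$. Part 1 gives $S_{R,p_1}(f)\lesssim1$. ∎

*Proof of Theorem 3.1.* Let $\phi$ be a trigonometric polynomial. Pairing the Littlewood–Paley pieces of $V$ and $|\phi|^2$ gives
$$\|\phi\|_E^2\lesssim\sum_RR^{-\gamma}\big\|P_R(|\phi|^2)\big\|_{q/2}.\tag{3.3}$$
For $Q,Q'\in\mathcal Q_R$ we have $P_R(\phi_Q\overline{\phi_{Q'}})=0$ unless $\operatorname{dist}(Q,Q')\le2R$. Hence
$$\|P_R(|\phi|^2)\|_{q/2}\lesssim\Big\|\sum_{Q\in\mathcal Q_R}|\phi_Q|^2\Big\|_{q/2}.$$
By density we may assume that $f$ is a trigonometric polynomial. Take $\phi=e^{it\Delta}f$ and use the triangle inequality in $L^{q/2}_t$. This gives
$$\|e^{it\Delta}f\|_{L^q_tE}^2\lesssim\sum_RS_{R,q}(f)^2.\tag{3.4}$$

Enumerate $\Gamma=\{\xi_1,\xi_2,\dots\}$ so that $|\hat f(\xi_n)|$ is nonincreasing. For $j\ge0$, let $f_j$ be the part of $f$ with $2^{dj}\le n<2^{d(j+1)}$, and let $c_j=2^{dj/2}|\hat f(\xi_{2^{dj}})|$. Then
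$$\|f_j\|_2\le2^{d/2}c_j,\qquad\|\hat f_j\|_\infty\le2^{-dj/2}c_j .$$
Also $c_0\le\|f\|_2$, and $c_j^2\le2\|f_{j-1}\|_2^2$ for $j\ge1$. Therefore $\sum_jc_j^2\lesssim\|f\|_2^2$.

Let $R=2^k$. We distinguish three ranges of $j$.

* For $j\le k$, Lemma 3.4(1) gives $S_{R,q}(f_j)\lesssim2^{-\delta(k-j)}c_j$.
* For $k<j\le2k$, Lemma 3.4(2) with $\epsilon=2^{-d(j-k)/2}$ gives $S_{R,q}(f_j)\lesssim2^{-\delta(j-k)}c_j$.
* The Fourier coefficients of $g=\sum_{j>2k}f_j$ are at most $R^{-d}\|f\|_2$, because $|\hat f(\xi_n)|\le n^{-1/2}\|f\|_2$. So Lemma 3.4(2) with $\epsilon=R^{-d/2}$ gives $S_{R,q}(g)\lesssim2^{-\delta k}\|f\|_2$.

Thus
$$S_{2^k,q}(f)\lesssim\sum_j2^{-\delta|j-k|}c_j+2^{-\delta k}\|f\|_2 .$$
By Young's inequality, the $\ell^2_k$ norm of the right side is $\lesssim\|f\|_2$. Insert this in (3.4). ∎

We record one more consequence of (3.3). Bernstein's inequality gives $\|P_R(|\phi|^2)\|_{q/2}\lesssim R^{d-2d/q}\|\phi\|_2^2$, and $d-2d/q-\gamma=4/q$. Hence
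$$\|P_{\le N}\phi\|_E\lesssim N^{2/q}\|\phi\|_2.\tag{3.5}$$

## 4. Weak solutions on the torus obey Strichartz bounds

In this section $\Lambda=\mathbb T^d$ and $F$ satisfies (1.1). All time intervals are compact and have length at most $1$.

### Exponents

Let $b=\min(a,1)$ and $p_*=\frac{2(d+2)}{d-2}$, so that $\sigma(p_*)=1$. Fix $q\in(q_0,2^*)$ so close to $q_0$ that $\gamma=2\sigma(q)<b$. Let $r$, $B$ and $E$ be as in Section 3.

Define $\rho\in(q_0,p_*)$ by $\sigma(\rho)=1-\gamma/b$. Then
$$\frac1r=\frac{a-b}{p_*}+\frac b\rho,\tag{4.1}$$
because both sides equal $(2+\gamma)/(d+2)$.

Fix $m$ with $\max(q_0,1+a)<m<2^*$, and define $\ell$ by $\ell'=m/(1+a)$. Then $2^*<\ell<\infty$, and direct computation gives
$$\frac2m+\sigma(m)-1=\frac{d-2}2-\frac dm<0,\qquad 1+\sigma(\ell)+(1+a)(\sigma(m)-1)=0.\tag{4.2}$$

With $\mathcal P=\{p_*,\rho,m\}$, define
$$\|z\|_{X(I)}=\|\nabla z\|_{L^q(I;E)}+\sum_{p\in\mathcal P}\|z\|_{L^p(I;B^{1-\sigma(p)}_{p,2})}.$$
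Since $q<p_*$, (3.1) gives
$$\|z\|_{L^q(I;E)}\lesssim\|z\|_{L^{p_*}(I\times\mathbb T^d)}\lesssim\|z\|_{X(I)}.\tag{4.3}$$

**Lemma 4.1.** *Let $t_0\in I$ and $\mathcal IG(t)=\int_{t_0}^te^{i(t-s)\Delta}G(s)\,ds$. The following estimates hold on $I$, uniformly in $N$:*
$$\|e^{i(t-t_0)\Delta}f\|_X\lesssim\|f\|_{H^1},\tag{4.4}$$
$$\|P_{\le N}z\|_X\lesssim\sum_{p\in\mathcal P\cup\{q\}}(N^2|I|)^{1/p}\,\|z\|_{L^\infty H^1},\tag{4.5}$$
$$\|\mathcal IP_{\le N}G\|_{L^qE}+N^{-1}\|\mathcal IP_{\le N}G\|_X\lesssim\|G\|_{L^{q'}E'},\tag{4.6}$$
$$\|\mathcal IP_{\le N}G\|_X\lesssim N^{1+\sigma(\ell)}\|G\|_{L^{\ell'}_{t,x}}.\tag{4.7}$$
*If $G$ and $\nabla G$ are bounded, then also*
$$\|\mathcal IP_{\le N}G\|_X\lesssim\|G\|_{L^{q'}E'}+\|\nabla G\|_{L^{q'}E'}.\tag{4.8}$$

*Proof.* Estimate (4.4) follows from Theorem 3.1, (S) and Minkowski's inequality. Estimate (4.5) follows from (3.5) and the Bernstein inequality $R^{1-\sigma(p)}\|P_Rz\|_p\lesssim R^{1+2/p}\|P_Rz\|_2$.

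By duality, Theorem 3.1 and (S) give
$$\Big\|\int_Ie^{-is\Delta}P_{\le N}G(s)\,ds\Big\|_2\lesssim\min\big(\|G\|_{L^{q'}E'},\ N^{\sigma(\ell)}\|G\|_{L^{\ell'}_{t,x}}\big).$$
To bound the $H^1$ norm of this integral, we either pay a factor $N$ or let the derivative fall on $G$. Composing with Theorem 3.1 or (4.4) gives (4.6)–(4.8) with $\int_I$ in place of $\int_{t_0}^t$.

The kernel $e^{i(t-s)\Delta}P_{\le N}$ has finite rank and is continuous. The input time exponents $q',\ell'$ are less than $2$, and all output time exponents exceed $2$. So (CK) gives the three estimates for bounded $G$. For general $G$ in (4.6) and (4.7), apply them to $G\mathbf 1_{\{|G|\le n\}}$ and let $n\to\infty$. ∎

**Lemma 4.2.** *On any interval $I$,*
$$\|(1+|z|^a)\phi\|_{L^{q'}E'}\lesssim\big(|I|^{1/r}+\|z\|_X^a\big)\|\phi\|_{L^qE}.$$

*Proof.* We have the pointwise bound
$$\big||z_1|^a-|z_2|^a\big|\lesssim(|z_1|+|z_2|)^{a-b}|z_1-z_2|^b.$$
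Both $\gamma$ and $\gamma/b$ lie in $(0,1)$. So (2.1), (4.1) and Hölder's inequality give, at each time,
$$\||z|^a\|_B\lesssim\|z\|_{p_*}^{a-b}\,\|z\|^b_{B^{\gamma/b}_{\rho,\infty}} .$$
Since $\gamma/b=1-\sigma(\rho)$, Hölder's inequality in time gives
$$\|1+|z|^a\|_{L^r(I;B)}\lesssim|I|^{1/r}+\|z\|_X^a.$$
Conclude with (3.2) and the identity $1/q'=1/r+1/q$. ∎

**Proposition 4.3.** *There is $\eta_0>0$ with the following property. Let $0<\eta\le\eta_0$, and let $u$ be a bounded weak solution on $J$, where $|J|\le\eta_0$. Suppose that*
$$\|e^{i(t-s)\Delta}P_{\le N}u(s)\|_{X(J)}\le\eta\qquad\text{for all }s\in J\text{ and all }N.\tag{4.9}$$
*Then $\|u\|_{X(J)}\le2\eta$.*

*Proof.* For $\lambda>0$ define
$$K(\lambda)=\sup\big\{\|P_{\le N}u\|_{X(I)}:\ N\ge1,\ I\subset J,\ |I|\le\lambda N^{-2}\big\}.$$
By (4.5), $K(\lambda)$ is finite for every $\lambda$, and $K(\lambda)\to0$ as $\lambda\to0$. Cutting intervals in half gives
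$$K(2\lambda)\le2K(\lambda).\tag{4.10}$$
We claim that, with $C$ independent of $\lambda$, $u$ and $J$,
$$K(\lambda)\le\eta+C\big(|J|^{1/r}+K(\lambda)^a\big)K(\lambda).\tag{4.11}$$

Write $K=K(\lambda)$. Fix $N$ and an interval $I=[t_0,t_1]\subset J$ with $|I|\le\lambda N^{-2}$. Put $z=P_{\le N}u$ and $h=u-z=\sum_{M>N}P_Mu$. By definition, $\|z\|_{X(I)}\le K$.

*Step 1: high frequencies.* Let $M>N$. Split $I$ into $4(M/N)^2$ equal intervals $I'$. Each has length at most $\lambda(2M)^{-2}$, so $\|P_{\le2M}u\|_{X(I')}\le K$.

We have $P_M=P_MP_{\le2M}$. Since $M\ge2$, we also have $P_M\phi=M^{-1}k_M*\nabla\phi$ for a vector kernel with $\|k_M\|_1\lesssim1$. Hence
$$\|P_Mu\|_{L^q(I';E)}\lesssim M^{-1}K,\qquad\|P_Mu\|_{L^m(I'\times\mathbb T^d)}\lesssim M^{\sigma(m)-1}K .$$
Sum the $q$-th and $m$-th powers, respectively, over the intervals $I'$. Then sum over $M$. Using $q>2$ and the inequality in (4.2), we get
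$$\|h\|_{L^q(I;E)}\lesssim\sum_{M>N}\Big(\frac MN\Big)^{2/q}M^{-1}K\lesssim N^{-1}K,\tag{4.12}$$
$$\|h\|_{L^m(I\times\mathbb T^d)}\lesssim\sum_{M>N}\Big(\frac MN\Big)^{2/m}M^{\sigma(m)-1}K\lesssim N^{\sigma(m)-1}K.\tag{4.13}$$

*Step 2: the equation for $z$.* By Sobolev embedding, $F(u)\in L^\infty_tL^1_x$. So every Fourier coefficient of $u$ satisfies Duhamel's formula, and
$$z(t)=e^{i(t-t_0)\Delta}P_{\le N}u(t_0)-i\,\mathcal IP_{\le N}F(u)(t).$$
By (4.9), the first term has $X(I)$ norm at most $\eta$.

Write $F(u)=F(z)+G_1+G_2$, where $G_1$ and $G_2$ are the restrictions of $F(z+h)-F(z)$ to $\{|h|\le1+|z|\}$ and to its complement. Put $V=1+|z|^a$. Then (1.1) gives, almost everywhere,
$$|F(z)|+|\nabla F(z)|\lesssim V(|z|+|\nabla z|),\qquad|G_1|\lesssim V|h|,\qquad|G_2|\lesssim|h|^{1+a}.$$

By (4.8), Lemma 4.2 and (4.3),
$$\|\mathcal IP_{\le N}F(z)\|_{X(I)}\lesssim(|J|^{1/r}+K^a)K .$$
By (4.6), Lemma 4.2 and (4.12),
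$$\|\mathcal IP_{\le N}G_1\|_{X(I)}\lesssim N\,(|J|^{1/r}+K^a)\,N^{-1}K .$$
By (4.7), (4.13) and the identity in (4.2),
$$\|\mathcal IP_{\le N}G_2\|_{X(I)}\lesssim N^{1+\sigma(\ell)}\big(N^{\sigma(m)-1}K\big)^{1+a}=K^{1+a}.$$
Taking the supremum over $N$ and $I$ proves (4.11).

*Step 3: induction on $\lambda$.* Choose $\eta_0\le1$ so that $C(\eta_0^{1/r}+(4\eta_0)^a)\le\frac14$. For small $\lambda$ we have $K(\lambda)\le2\eta$. Whenever $K(\lambda)\le2\eta$, (4.10) gives $K(2\lambda)\le4\eta$. Then (4.11) improves this to $K(2\lambda)\le2\eta$.

Hence $K(\lambda)\le2\eta$ for all $\lambda$. Taking $\lambda=N^2$ gives $\|P_{\le N}u\|_{X(J)}\le2\eta$ for every $N$. For each $t$, $P_{\le N}u(t)\to u(t)$ in $H^1$. The spatial norms that define $X$ are lower semicontinuous on $H^1$, so Fatou's lemma completes the proof. ∎

## 5. Local uniqueness and Theorem B

**Proposition 5.1.** *Consider (NLS) on $\mathbb R^d$, or the equation with any nonlinearity satisfying (1.1) on $\mathbb T^d$. There is $\varepsilon_0>0$, depending only on the equation, with the following property. Let $u,v$ be bounded weak solutions on an interval $J$ with $u(t_0)=v(t_0)=f$, and suppose that*
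$$\limsup_{t\to t_0}\ \max\big(\|u(t)-f\|_{\mathcal H},\|v(t)-f\|_{\mathcal H}\big)<\varepsilon_0 .$$
*Then $u=v$ on a neighbourhood of $t_0$ in $J$.*

*Proof.* Shrink $J$ to a compact neighbourhood of $t_0$ in $J$ on which $u$ and $v$ stay within distance $\varepsilon_0$ of $f$. Put $w=u-v$ and $G=F(u)-F(v)$.

*The torus.* Choose $M$ with $\|f-P_{\le M}f\|_{H^1}\le\varepsilon_0$. Apply (4.4) to $u(s)-P_{\le M}f$, and apply (4.5) to the free evolution of $P_{\le M}f$. Uniformly in $s\in J$ and $N$, this gives
$$\|e^{i(t-s)\Delta}P_{\le N}u(s)\|_{X(J)}\lesssim\varepsilon_0+\sum_{p\in\mathcal P\cup\{q\}}(M^2|J|)^{1/p}\|f\|_{H^1}.$$
The same bound holds for $v$. If $\varepsilon_0$ is small and $J$ is short, Proposition 4.3 therefore gives $\|u\|_{X(J)}+\|v\|_{X(J)}\lesssim\varepsilon_0$.

Since $q<2^*$, (3.1) shows that $w\in L^q(J;E)$ and that $P_{\le N}w\to w$ in this space. Moreover, $P_{\le N}w=-i\mathcal IP_{\le N}G$. By (4.6), (1.1) and Lemma 4.2,
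$$\|w\|_{L^q(J;E)}\lesssim\big(|J|^{1/r}+\varepsilon_0^a\big)\|w\|_{L^q(J;E)} .$$
For small $\varepsilon_0$ and $|J|$, this forces $w=0$.

*Euclidean space.* We use the classical argument [Ca, CKSTT, TV]. We have $w\in L^\infty_tL^{2^*}_x$ and $G\in L^\infty_tL^{(2^*)'}_x$. So the equation for $w$ can be tested against free evolutions of Schwartz functions. This gives
$$w(t)=-i\int_{t_0}^te^{i(t-s)\Delta}G(s)\,ds.$$
By (KT), the norm $\|w\|_S=\|w\|_{L^\infty(J;L^2)}+\|w\|_{L^2(J;L^{2^*})}$ is finite.

Choose a bounded function $g$ with $\|f-g\|_{2^*}\le\varepsilon_0$. Then
$$|G|\lesssim\|g\|_\infty^a|w|+\big(|u-g|^a+|v-g|^a\big)|w| .$$
Place the first term in $L^1_tL^2_x$ and the second in $L^2_tL^{(2^*)'}_x$. Then (KT) and Hölder's inequality give
$$\|w\|_S\lesssim\big(|J|\,\|g\|_\infty^a+\varepsilon_0^a\big)\|w\|_S .$$
Again $w=0$ for small $\varepsilon_0$ and $|J|$. ∎

*Proof of Theorem B.* The set of times at which two strong solutions agree is closed by continuity. It is open by Proposition 5.1. Since it is nonempty, it is the whole interval. ∎

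## 6. Proofs of Theorems C and A

*Proof of Theorem C(1).* Suppose that an open interval $I'\subset I$ meets $\Sigma$ but contains no blow-up time. Then the following holds.

> (∗) If $s\in I'$ is an endpoint of an open interval of regular times, then $u$ is strong on that interval up to and including $s$.

Indeed, the one-sided limit at $s$ exists in $\mathcal H$, and it equals $u(s)$ by continuity in $\mathcal D'$.

By (∗), an isolated point of $\Sigma'=\Sigma\cap I'$ would be regular. So $\Sigma'$ is a nonempty locally compact space with no isolated points.

Apply (LWP) at each $f\in\mathcal H$ with $\varepsilon=\varepsilon_0/3$. Since $\mathcal H$ is separable, countably many of the resulting balls
$$\mathcal B_n=\{g:\|g-f_n\|_{\mathcal H}\le\tau_n\}$$
cover $\mathcal H$. The sets $\Sigma_n=\{t\in\Sigma':u(t)\in\mathcal B_n\}$ are closed in $\Sigma'$, because $\mathcal B_n$ is closed in $\mathcal D'$. They cover all but countably many points of $\Sigma'$, and single points are nowhere dense in $\Sigma'$.

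By Baire's theorem, some $\Sigma_n$ has nonempty interior in $\Sigma'$. So there is an open interval $I''\subset I'$ with
$$|I''|\le\tau_n,\qquad I''\cap\Sigma\ne\emptyset,\qquad u(I''\cap\Sigma)\subset\mathcal B_n .$$
We claim that
$$\|u(t)-f_n\|_{\mathcal H}\le\varepsilon_0/3\qquad\text{for all }t\in I''.\tag{6.1}$$

For $t\in I''\cap\Sigma$, this follows from the choice of $\mathcal B_n$. For $t\in I''\setminus\Sigma$, the component of $I''\setminus\Sigma$ that contains $t$ has an endpoint $s\in I''\cap\Sigma$. By (∗), $u$ is strong on the closed interval between $s$ and $t$. By Theorem B, it agrees there with the solution that (LWP) provides for the datum $u(s)\in\mathcal B_n$. Since $|t-s|\le\tau_n$, (6.1) follows.

By (6.1), $u$ is a bounded weak solution on $I''$. Take $t_0\in I''\cap\Sigma$. Then $\|u(t)-u(t_0)\|_{\mathcal H}\le2\varepsilon_0/3$ on $I''$. Let $v$ be the local strong solution with $v(t_0)=u(t_0)$. Proposition 5.1 gives $u=v$ near $t_0$. So $t_0$ is regular, which is a contradiction.

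Hence the blow-up times are dense in $\Sigma$. Each blow-up time is a limit of regular times, so $\Sigma$ has empty interior. ∎

*Proof of Theorem C(2).* Suppose that $u$ is strong on an open interval with endpoint $T\in I$. This interval contains a time $t$ at which $u(t)$ is the datum of a global strong solution. By Theorem B, $u$ equals that solution on the interval, so $u$ has a limit at $T$.

Thus there are no blow-up times, and $\Sigma=\emptyset$ by part 1. Theorem B now identifies $u$ with a global strong solution on all of $I$. ∎

*Proof of Theorem A.* The times with $u(t)\in\mathcal H$ are dense in $I$. By (GWP), each such $u(t)$ is the datum of a global strong solution. Apply Theorem C(2) and Theorem B. ∎

## 7. Proof of Corollary D

*(N$_\kappa$) implies (U$_\kappa$).* The map $u(t)\mapsto\overline{u(-t)}$ preserves the equation, so (N$_\kappa$) also holds at left endpoints. Therefore a bounded weak solution with $\sup_t\|u(t)\|_{\mathcal H}<\kappa$ has no blow-up times. It is strong by Theorem C(1), and Theorem B gives (U$_\kappa$).

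*(U$_\kappa$) implies (N$_\kappa$).* Let $v$ be strong on $(T_0,T)$ with $\sup_t\|v(t)\|_{\mathcal H}<\kappa$. By the equation, $t\mapsto\langle v(t),\phi\rangle$ is Lipschitz for each test function $\phi$. So, as $t\uparrow T$, $v(t)$ converges weakly in $\mathcal H$ to some $v^*$ with $\|v^*\|_{\mathcal H}<\kappa$.

By (LWP), for small $\tau>0$ there is a strong solution $\tilde v$ on $(T-\tau,T+\tau)$ with $\tilde v(T)=v^*$ and $\sup_t\|\tilde v(t)\|_{\mathcal H}<\kappa$. Define $u=v$ for $t<T$ and $u=\tilde v$ for $t\ge T$. Since $u$ is weakly continuous at $T$, it is a bounded weak solution on $(T-\tau,T+\tau)$. By (U$_\kappa$), $u=\tilde v$. Hence $v(t)\to v^*$ in $\mathcal H$.

*The thresholds.* A strong solution on $\mathbb R^d$ that blows up at a finite time $T$ satisfies
$$\limsup_{t\uparrow T}\|\nabla v(t)\|_2\ge\|\nabla W\|_2.$$
This is due to Killip and Visan for $d\ge5$ [KV1]. For radial solutions with $d=3,4$ it is due to Kenig and Merle [KM, Corollaries 5.16 and 5.18]. The first implication above, which applies equally to radial solutions, gives the positive statements.

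On $\mathbb R^3$, finite-time type II blow-up was first constructed by Schmid [Sc]. By Kim [Ki, Theorem 1.1], for every $\delta^*>0$ there is a radial strong solution that blows up in finite time and stays within $\dot H^1$ distance $\delta^*$ of the rescalings and phase rotations of $W$. So (N$_\kappa$) fails for every $\kappa>\|\nabla W\|_2$. The gluing construction above then produces two distinct radial solutions that violate (U$_\kappa$). ∎

## References

[BD] J. Bourgain, C. Demeter, *The proof of the $l^2$ decoupling conjecture*, Ann. of Math. 182 (2015).

[BGT] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).

[Ca] T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, 2003.

[CW] T. Cazenave, F. Weissler, *The Cauchy problem for the critical nonlinear Schrödinger equation in $H^s$*, Nonlinear Anal. 14 (1990).

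[CH1] X. Chen, J. Holmer, *The derivation of the $\mathbb T^3$ energy-critical NLS from quantum many-body dynamics*, Invent. Math. 217 (2019).

[CH2] X. Chen, J. Holmer, *The unconditional uniqueness for the energy-critical nonlinear Schrödinger equation on $\mathbb T^4$*, Forum Math. Pi 10 (2022).

[CHS] X. Chen, J. Holmer, S. Shen, *Uniqueness of global weak solutions for the defocusing energy-critical NLS*, arXiv:2611.14175.

[CK] M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).

[ChH] P.-H. Chung, D. Han, *Threshold scattering for the three-dimensional focusing energy-critical nonlinear Schrödinger equation*, arXiv:2610.10658.

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global well-posedness and scattering for the energy-critical nonlinear Schrödinger equation in $\mathbb R^3$*, Ann. of Math. 167 (2008).

[Do] B. Dodson, *Global well-posedness and scattering for the focusing, cubic Schrödinger equation in dimension $d=4$*, Ann. Sci. Éc. Norm. Supér. 52 (2019).

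[HTT] S. Herr, D. Tataru, N. Tzvetkov, *Global well-posedness of the energy-critical nonlinear Schrödinger equation with small initial data in $H^1(\mathbb T^3)$*, Duke Math. J. 159 (2011).

[IP] A. Ionescu, B. Pausader, *The energy-critical defocusing NLS on $\mathbb T^3$*, Duke Math. J. 161 (2012).

[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[KM] C. Kenig, F. Merle, *Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schrödinger equation in the radial case*, Invent. Math. 166 (2006).

[KV1] R. Killip, M. Visan, *The focusing energy-critical nonlinear Schrödinger equation in dimensions five and higher*, Amer. J. Math. 132 (2010).

[KV2] R. Killip, M. Visan, *Nonlinear Schrödinger equations at critical regularity*, Clay Math. Proc. 17 (2013).

[KV3] R. Killip, M. Visan, *Scale invariant Strichartz estimates on tori and applications*, Math. Res. Lett. 23 (2016).

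[Ki] T. Kim, *Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schrödinger equation*, arXiv:2610.26127.

[Kw] B. Kwak, *Global well-posedness of the energy-critical nonlinear Schrödinger equations on $\mathbb T^d$*, arXiv:2411.18163.

[KK] B. Kwak, S. Kwon, *Critical local well-posedness of the nonlinear Schrödinger equation on the torus*, arXiv:2411.17147.

[LZ] Y. Luo, J. Zheng, *Unconditional uniqueness for the cubic nonlinear Schrödinger equation in $H^{1/2}(\mathbb T^3)$*, arXiv:2610.34733.

[RV] E. Ryckman, M. Visan, *Global well-posedness and scattering for the defocusing energy-critical nonlinear Schrödinger equation in $\mathbb R^{1+4}$*, Amer. J. Math. 129 (2007).

[Sc] T. Schmid, *Blow up dynamics for the 3D energy-critical nonlinear Schrödinger equation*, arXiv:2308.01883.

[Sh] S. Shen, *Unconditional uniqueness for the energy-critical and energy-supercritical quadratic NLS*, arXiv:2607.07155.

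[SZ] Q. Su, Z. Zhao, *Scattering below the ground state for the three-dimensional focusing energy-critical NLS*, arXiv:2609.30228.

[TV] T. Tao, M. Visan, *Stability of energy-critical nonlinear Schrödinger equations in high dimensions*, Electron. J. Differential Equations (2005), No. 118.

[Vi] M. Visan, *The defocusing energy-critical nonlinear Schrödinger equation in higher dimensions*, Duke Math. J. 138 (2007).

[Yu] H. Yue, *Global well-posedness for the energy-critical focusing nonlinear Schrödinger equation on $\mathbb T^4$*, J. Differential Equations 280 (2021).
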